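\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem*{theoremA}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Rind}{Rind}
\newcommand{\cSpec}{\mathsf{Spec}}
\newcommand{\ot}{\otimes}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\C}{\mathscr{C}}
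\newcommand{\Z}{\mathscr{Z}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\w}{\mathbf{w}}

\title{Diagonals and prime ideal spectra for small quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify thick ideals, and compute the prime ideal spectrum, for the stable categories of small quantum groups and small quantum Borels in every Dynkin type and at every root of unity. The same is done for all finite-dimensional pointed Hopf algebras of Cartan type over abelian groups. In particular, cohomological support for the small quantum group has the tensor product property. We also show that thick ideals in the stable category of an arbitrary finite tensor category are centrally generated.
\end{abstract}

\maketitle

\section{Introduction}

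Thick tensor ideals in the stable category of a finite group scheme are classified by the projective spectrum of cohomology. Equivalently, that space is the prime ideal spectrum in the sense of Balmer \cite{Ba05}. The analogous statement for small quantum groups has long been expected. Negron and Pevtsova \cite{NP1} proved it for quantum complete intersections, and for small quantum Borels in type $A$ at odd order parameters. The restriction on the type comes from their use of $q$-regular sequences in the De Concini--Kac algebra.

For the full small quantum group less is known. At large odd order, \cite{NP2} computes the spectrum in type $A_1$ and approximates it by the Springer resolution in type $A$. A classification for quantum Borels at large odd order is stated in \cite{NVY1} as a consequence of \cite{BKN}, whose arguments are questioned in \cite[\S 8.7]{NP1}. We use neither of these two papers. The tensor product property for the small quantum group is listed as open in \cite{BKN}. Most recently, Coulembier \cite{Co} proved naturality of support for Levi subalgebras of the Borel, and for modules which extend to the big quantum group.

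Here we remove the restrictions on the type, the order of $q$, and the grouplikes. Over an algebraically closed field of characteristic $0$ we treat two families.
\begin{enumerate}
\item[(Q)] The braided categories $\rep u(G_q)$ of \cite{Ne}, for any semisimple group $G$ and any root of unity $q$.
\item[(P)] The categories $\rep\mathsf u$, for $\mathsf u$ a finite-dimensional pointed Hopf algebra with abelian group of grouplikes and infinitesimal braiding of Cartan type. We include their Drinfeld centers, and all finite tensor categories Morita equivalent to $\rep\mathsf u$.
\end{enumerate}
Family (P) contains quantum complete intersections and Lusztig's algebras $u_q(\mathfrak g)$, together with their Borel and parabolic subalgebras. Below, $\mathrm C(\C)$ is the categorical center of cohomology from \cite{NVY2}.

\begin{theoremA}[\ref{thm:main}, \ref{cor:main}]
For $\C$ in {\rm(Q)} or {\rm(P)}, cohomological support classifies thick ideals in $\stab(\C)$, and there is a homeomorphism
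\[
\Proj\mathrm C(\C)\overset{\cong}\longrightarrow\cSpec(\stab(\C)).
\]
For the small quantum groups {\rm(Q)}, and for the quantum Borels of \cite{NP1} in any type, the left side is $\Proj\Ext^*_\C(\1,\1)$ and all objects satisfy
\[
\supp(M\ot N)=\supp(M)\cap\supp(N).
\]
\end{theoremA}

At odd order larger than the Coxeter number, the spectrum of the small quantum group is therefore the projectivized nilpotent cone, as predicted in \cite{NP2}. The theorem also verifies, for (Q) and (P), the conjecture of Nakano, Vashaw, and Yakimov \cite{NVY2} that $\Proj\mathrm C(\C)$ is always the spectrum. We pass from braided to non-braided categories by the following answer to \cite[Question 4.2]{NP1}.

\begin{theoremA}[\ref{thm:central}, \ref{cor:closed}]
For any finite tensor category $\C$ over a perfect field, all thick ideals in $\stab(\C)$ are centrally generated, and $\cSpec(\stab(\C))$ is a closed subspace of $\cSpec(\stab(Z(\C)))$.
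\end{theoremA}

\subsection{Methods}
For non-degenerate braided $\C$ we have $Z(\C)=\C\boxtimes\C^{\rm rev}$, and the induction of the unit plays the role of the diagonal. We show that thick ideals are classified once this diagonal generates a suitable Koszul object. For the small quantum group, that condition descends from a finite resolution of the unit in the Drinfeld center of the \emph{big} quantum group (Theorem \ref{thm:resolution}). The resolution is obtained from the fact that sheaves on the quantum double coset space $B\backslash G/B$ build the diagonal from line bundles.

Classically, this last fact can be deduced from the semiorthogonal decompositions of Samokhin and van der Kallen \cite{SvdK}, which suggested our approach. We give a direct proof with Demazure functors (cf.\ \cite{AK}). The weights by which we twist in that proof are those underlying Steinberg's basis \cite{St}.

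\subsection{Structure of the paper}
Sections \ref{sect:ftc}--\ref{sect:diag} concern general finite tensor categories. Sections \ref{sect:big} and \ref{sect:small} treat the big and small quantum group in the simply-connected case. Section \ref{sect:isog} shows that the choice of grouplikes is immaterial, and Section \ref{sect:main} collects the results. Section \ref{sect:closing} describes what remains open.

\section{Finite tensor categories and the Hopkins property}\label{sect:ftc}

The field $k$ is algebraically closed unless stated otherwise, and has characteristic $0$ from Section \ref{sect:diag} on.

\subsection{Conventions}
Let $\C$ be a finite tensor category and $D(\C)$ its bounded derived category. An \emph{ideal} is a thick two-sided ideal, and $\langle M\rangle$ is the ideal generated by $M$. Ideals are closed under duals. Every nonzero ideal contains the perfect complexes, so the nonzero ideals of $D(\C)$ are the ideals of $\stab(\C)$. Prime ideals and $\cSpec$ are as in \cite[\S 6]{NP1}.

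The forgetful functor $F:Z(\C)\to\C$ has exact left and right adjoints $L$ and $R$, which are exchanged by duality. We have the projection formula $R(X)\ot W\cong R(X\ot FW)$, and likewise for $L$.

\subsection{Koszul objects}
Let $\mathrm H(\C)$ be the even part of $\Ext^*_\C(\1,\1)$. A homogeneous class $y$ is \emph{central} if $y\ot V=V\ot y$ for all simple $V$. The central classes span a subalgebra $\mathrm C(\C)$, the even part of the categorical center of \cite{NVY2}. It contains the image of $\mathrm H(Z(\C))$, and equals $\mathrm H(\C)$ if $\C$ is braided.

We say $\C$ satisfies (Fg) if $\mathrm C(\C)$ is finitely generated and each $\Ext^*_\C(\1,M)$ is a finite module over it. In that case $\supp(M)$ is the set of homogeneous primes of $\mathrm C(\C)$ containing the annihilator of $\Ext^*_\C(M,M)$. In the stable category we discard the irrelevant prime.

For $y$ of degree $d$, let $K(y)$ be the cone of $y:\1[-d]\to\1$. For a sequence $y=(y_1,\dots,y_r)$ put $K(y)=K(y_1)\ot\dots\ot K(y_r)$, and let $V(y)$ be the vanishing locus. The following is standard.

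\begin{lemma}\label{lem:koszul}
Assume {\rm(Fg)}, and let $y$ be a sequence of central classes. Then $\langle K(y)\rangle=\{M:\supp(M)\subset V(y)\}$, and $\supp(K(y)\ot M)=V(y)\cap\supp(M)$.
\end{lemma}

\begin{proof}
The operator $y_i\ot M-M\ot y_i$ is natural in $M$ and vanishes on simples, so it is nilpotent on every $M$. Its two terms commute, so one is nilpotent exactly when the other is. Hence the objects on which $y_i$ acts nilpotently form an ideal, and this ideal contains $K(y_i)$. Conversely, if $y_i^n$ kills $M$ then $M$ is a summand of $K(y_i^n)\ot M$, which is built from $K(y_i)\ot M$. Iterating gives the first claim. The second follows from the long exact sequence of a cone and Nakayama's lemma.
\end{proof}

\subsection{The Hopkins property}

\begin{definition}
We say $\C$ has the \emph{Hopkins property} if it satisfies (Fg), and each $M$ in $D(\C)$ has $\langle M\rangle=\langle K(y)\rangle$ for some sequence $y$ of central classes.
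\end{definition}

\begin{proposition}\label{prop:hopkins}
Suppose $\C$ has the Hopkins property.
\begin{enumerate}
\item[(a)] Support gives a bijection between ideals of $\stab(\C)$ and specialization closed subsets of $\Proj\mathrm C(\C)$.
\item[(b)] The map $\p\mapsto\{M:\p\notin\supp(M)\}$ is a homeomorphism from $\Proj\mathrm C(\C)$ to $\cSpec(\stab(\C))$.
\item[(c)] If $M$ or $N$ centralizes the simples, then $\supp(M\ot N)=\supp(M)\cap\supp(N)$.
\item[(d)] Let $\C'$ satisfy {\rm(Fg)}, and let $\Phi:\C\to\C'$ be a tensor functor preserving central classes. Then $\supp(\Phi M)$ is the preimage of $\supp(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:koszul}, $N\in\langle M\rangle$ if and only if $\supp(N)\subset\supp(M)$, and all closed sets are supports. Since the space is Noetherian, (a) follows.

The product of $\langle K(y)\rangle$ and $\langle K(y')\rangle$ lies in both ideals and contains $K(y,y')$. So products of ideals correspond to intersections of subsets. Let $\Theta$ correspond to a prime ideal. The closed sets not contained in $\Theta$ are then stable under intersection, so there is a smallest one, and it is irreducible. If $\p$ is its generic point, the prime is $\{M:\p\notin\supp(M)\}$. Conversely, each such ideal is prime. Basic closed sets of $\cSpec$ correspond to supports, which proves (b).

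In (c), $M\ot N$ generates the product of $\langle M\rangle$ and $\langle N\rangle$ \cite[proof of Lemma 6.6]{NP1}. In (d), $\langle M\rangle=\langle K(y)\rangle$ implies $\langle\Phi M\rangle=\langle K(\Phi y)\rangle$.
\end{proof}

\section{Central generation of ideals}\label{sect:central}

In Theorem \ref{thm:central} and Corollary \ref{cor:closed} the field need only be perfect.

\begin{theorem}\label{thm:central}
For any finite tensor category $\C$ and any $M$ in $D(\C)$,
\[
\langle M\rangle=\langle FR(M\ot M^*)\rangle.
\]
In particular, all ideals are centrally generated.
\end{theorem}

\begin{proof}
By adjunction, the coevaluation $F(\1)=\1\to M\ot M^*$ factors through the counit $FR(M\ot M^*)\to M\ot M^*$. Tensor with $M$ and compose with evaluation. This factors the identity of $M$ through $FR(M\ot M^*)\ot M$, and gives one inclusion.

For the other we show $FR(N)\in\langle N\rangle$ for all $N$. We have $FR(N)=\int_XX\ot N\ot X^*$ \cite{Sh1}. This is $\mathsf A\triangleright N$, where $\mathsf A=\int_XX\boxtimes X^*$ is an object of $\C\boxtimes\C$, and $\triangleright$ is the biexact action with $(X\boxtimes Y)\triangleright N=X\ot N\ot Y$. Over a perfect field, the composition factors of $\mathsf A$ are summands of products $V\boxtimes V'$ of simples. So $FR(N)$ is built from summands of the objects $V\ot N\ot V'$.
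\end{proof}

The next statement was proposed in \cite[Remark 6.4]{NP1}.

\begin{corollary}\label{cor:closed}
The map $\mathscr P\mapsto F^{-1}\mathscr P$ is a homeomorphism from $\cSpec(\stab(\C))$ onto the closed set of primes of $\stab(Z(\C))$ which do not contain $R(\1)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:central}, a proper ideal $\mathscr P$ is generated by $F(F^{-1}\mathscr P)$, and is prime if and only if $F^{-1}\mathscr P$ is prime. Also $FR(\1)$ generates the unit ideal, so $R(\1)\notin F^{-1}\mathscr P$.

Now let $\mathscr Q$ be a prime not containing $R(\1)$. The projection formula gives $R\langle F\mathscr Q\rangle\subset\mathscr Q$. If $FW\in\langle F\mathscr Q\rangle$, then $R(\1)\ot W\cong RFW$ is in $\mathscr Q$, so $W\in\mathscr Q$. Thus $\mathscr Q=F^{-1}\langle F\mathscr Q\rangle$, and our map is a bijection. Basic closed sets match, since each principal ideal has a single central generator.
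\end{proof}

\begin{corollary}\label{cor:center}
If $Z(\C)$ has the Hopkins property, then so does $\C$.
\end{corollary}

\begin{proof}
We have $\Ext^*_\C(\1,M)=\Ext^*_{Z(\C)}(\1,RM)$, and $\mathrm H(Z(\C))$ maps into $\mathrm C(\C)$. This gives (Fg). If $\langle R(M\ot M^*)\rangle=\langle K(y)\rangle$, then $\langle M\rangle=\langle K(Fy)\rangle$.
\end{proof}

\section{Classifying thick ideals via the diagonal}\label{sect:diag}

A braided category is \emph{non-degenerate} if its M\"uger center is trivial.

\begin{definition}
A finite tensor category $\C$ satisfies $(\Delta)$ if there are classes $z_1,\dots,z_n$ in $\Ext^2_{Z(\C)}(\1,\1)$ with $F(z_i)=0$ and $K(z)\in\langle R(\1)\rangle$.
\end{definition}

This condition is stable under Deligne products. Note that $R(X)$ is a summand of $RFR(X)\cong R(\1)\ot R(X)$. Hence $\langle R(\1)\rangle$ is the thick subcategory generated by all $R(X)$, and by duality it contains all $L(X)$.

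\begin{theorem}\label{thm:diag}
A non-degenerate braided finite tensor category which satisfies $(\Delta)$ has the Hopkins property.
\end{theorem}

We use Hopkins' theorem in the following form \cite[Theorem 3.2]{CI}. Let $A$ be a polynomial ring on generators of degree $2$, and let $E,E'$ be dg $A$-modules with finitely generated cohomology. If the support of $H^*(E')$ lies in that of $H^*(E)$, then $E'$ is in the thick subcategory generated by $E$.

\begin{proof}
By \cite{Sh2} we may identify $Z(\C)$ with $\C\boxtimes\C^{\rm rev}$, and $F$ with the tensor product. As $\Ext^1_\C(\1,\1)=0$ \cite[Theorem 4.4.1]{EGNO}, the K\"unneth formula and $F(z_i)=0$ give
\[
z_i=x_i\boxtimes1-1\boxtimes x_i,\qquad x_i\in\Ext^2_\C(\1,\1).
\]
Let $A$ be the polynomial ring on variables $x_1,\dots,x_n$.

\emph{Finite generation.} Take a nonzero projective $P$. Each $R(X)\ot(P\boxtimes\1)\cong R(X\ot P)$ is perfect. Hence so is $K(z)\ot(P\boxtimes\1)\cong P\boxtimes K(x)$, and therefore $K(x)$ is perfect. So $\Ext^*(\1,K(x)\ot M)$ is finite-dimensional for each $M$. For any $N$, the quotient of $\Ext^*(\1,N)$ by $x_i$ embeds in $\Ext^*(\1,K(x_i)\ot N)$. Removing one factor at a time, the graded Nakayama lemma shows that $\Ext^*(\1,M)$ is finite over $A$. This gives (Fg).

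\emph{An object of $\langle M\rangle$.} Let $I$ be an injective resolution of $\1$, and lift each $x_i$ to a chain map of $I$. Let $x_i$ act on the $i$-th factor of $J=I^{\ot n}$. Then $J$ is an injective resolution of $\1$ with a strict action of $A$. The dg $A$-module $E(M)=\Hom(\1,J\ot M)$ has cohomology $\Ext^*(\1,M)$.

Let $\Pi$ be right adjoint to $X\mapsto X\boxtimes\1$, so that $\Pi(X\boxtimes Y)=X\ot_k\Hom(\1,Y)$. Consider the triangulated functor
\[
\Theta:D(Z(\C))\to D^+(\Ind\C),\qquad\Theta(W)=\mathrm R\Pi\big(W\ot(\1\boxtimes M)\big).
\]
The functor $R$ is exact and preserves injectives, and $\Pi R$ is right adjoint to the identity. So $\Theta(RX)=\mathrm R\Pi(R(X\ot M))=X\ot M$. By $(\Delta)$ we get $\Theta(K(z))\in\langle M\rangle$.

On the other hand, $K(z)\ot(\1\boxtimes M)$ is represented by the Koszul complex of the operators $z_i$ on the complex of injectives $J\boxtimes(J\ot M)$. Applying $\Pi$ gives the Koszul complex of the $x_i\ot1-1\ot x_i$ on $J\ot_kE(M)$, which computes a derived tensor product over $A$. Thus
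\begin{equation}\label{eq:inM}
J\ot^{\rm L}_AE(M)\in\langle M\rangle.
\end{equation}

\emph{Conclusion.} Let $a=(a_1,\dots,a_r)$ be homogeneous generators for the annihilator in $A$ of $\Ext^*(M,M)=H^*(E(M\ot M^*))$. Then $M\in\langle K(a)\rangle$ by Lemma \ref{lem:koszul}. By Hopkins' theorem, $E(M\ot M^*)$ generates the Koszul complex of $a$ on $A$. Apply $J\ot_A^{\rm L}-$ and use \eqref{eq:inM} for $M\ot M^*$. We find that the Koszul complex $Y$ of $a$ on $J$ lies in $\langle M\rangle$.

Each $a_j$ is nilpotent, in the derived category, on $K(a)\ot J$. It is then also nilpotent on the iterated cones of the other $a_i$ on this complex. An object with a nilpotent endomorphism lies in the thick subcategory generated by the cone of that endomorphism. Hence $K(a)\ot J\cong K(a)$ is in the thick subcategory generated by $K(a)\ot Y$. So $\langle K(a)\rangle=\langle M\rangle$.
\end{proof}

\section{Demazure functors and the center of $\Rep G_q$}\label{sect:big}

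Let $G$ be almost-simple and simply-connected, with weight lattice $X$, simple roots $\alpha_i$, and fundamental weights $\omega_i$. Let $q$ be any root of unity. We write $\Rep G_q$ for the integrable $X$-graded modules over Lusztig's divided power algebra \cite{Lu}, and $\rep G_q$ for the finite-dimensional ones. Similar notation applies to the negative Borel $B$ and the standard parabolics $P_J$. Representations of $G_q$ and $B_q$ are right comodules over the quantum function algebras $\O$ and $\O_B$.

The center of $\Rep G_q$ is the category $YD(\O)$ of left $\O$-modules with a right $\O$-coaction $\delta$ satisfying
\begin{equation}\label{eq:yd}
\delta(hm)=h_2m_0\ot h_3m_1S^{-1}(h_1).
\end{equation}
The free object on a comodule $V$ is $L(V)=\O\ot V$, with coaction determined by \eqref{eq:yd}. This section is devoted to the following result.

\begin{theorem}\label{thm:resolution}
The unit $k$ lies in the thick subcategory of $D^b(YD(\O))$ generated by the objects $L(V)$ with $V$ in $\rep G_q$.
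\end{theorem}

\subsection{Recollections}
Let $\D_J$ be derived induction from $B_q$ to $P_{J,q}$ followed by restriction, with counit $\epsilon_J:\D_J\to\mathrm{id}$. We use this only for minimal parabolics and for $G$, and write $\D_i$ and $\D_G$. For a word $\w=(i_1,\dots,i_n)$ put $\D_\w=\D_{i_1}\cdots\D_{i_n}$. We need two known facts.
\begin{enumerate}
\item[(I)] $\D_J(k)=k$. If $\lambda$ is dominant and $\w$ is a reduced word for $w$, then $\D_\w(k_\lambda)$ is the dual Demazure module for $(w,\lambda)$, in degree $0$. In particular it depends only on $w$, and is a $G_q$-module for $w=w_0$.
\item[(II)] $\O_B$ is Noetherian of finite global dimension.
\end{enumerate}
Fact (I) goes back to \cite{APW}. For general $q$ it follows from Kashiwara's string property \cite{Ka}; see \cite{RH,Wo}. The filtrations used in \cite[\S 3]{RH} are defined over $\mathbb Z[v^{\pm1}]$, so the order of $q$ plays no role. For (II), $\O_B$ is the smash product of $k[X]$ with the graded dual of Lusztig's algebra $U^-$. That dual is an iterated Ore extension of $k$, by the integral Levendorskii--Soibelman relations for the dual PBW basis \cite[\S 4]{Ki}.

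We also use the tensor identities for induction and the usual rank one facts. Namely, $\D_i$ preserves $D^b(\rep B_q)$. If $\langle\omega,\alpha_i^\vee\rangle=1$, then $\D_i(k_{-\omega})=0$, and there is an exact sequence of $B_q$-modules
\begin{equation}\label{eq:V}
0\to k_{\omega-\alpha_i}\to V\to k_\omega\to0
\end{equation}
in which $V$ is a $P_{i,q}$-module. Finally, (I) shows that $\epsilon_J$ is invertible on complexes restricted from $P_{J,q}$, and that $\D_J(\epsilon_J)$ is invertible.

\subsection{Sheaves on $B\backslash G/B$}
Let $\mathscr H$ be the category of left $\O$-modules in the monoidal category of $\O_B$-bicomodules. It contains $\O$ and $\O_B$. Objects of $\mathscr H$ can be tensored on the right by left or right $\O_B$-comodules, with the missing coaction taken to be trivial.

Induction with respect to the right coaction preserves the remaining structures. Each $M$ in $\mathscr H$ embeds in $M\ot\O_B$, which is injective as a right comodule. So the functors $\D_J$, their counits, and the tensor identities lift to $D^+(\mathscr H)$. They commute with the conservative forgetful functor to $D^+(\Rep B_q)$.

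\begin{lemma}\label{lem:descent}
Let $\w$ be a reduced word for $w$, and suppose $s_iw<w$ for all $i\in J$. Then $\epsilon_J$ is invertible on $\D_\w M$ for all $M$ in $D^+(\mathscr H)$.
\end{lemma}

\begin{proof}
We may work in $D^+(\Rep B_q)$. Let $\Xi(M)$ be the cone of $\epsilon_J$ on $\D_\w M$, formed using functorial injective resolutions. On modules, $\Xi$ has cohomology in degrees $\geq-1$, and this cohomology commutes with filtered colimits. So it suffices to show $\Xi(M)=0$ for finite-dimensional $M$.

For dominant $\lambda$, the module $\D_\w k_\lambda$ is restricted from $P_{J,q}$ by (I). Hence $\Xi(V\ot k_\lambda)=0$ for all $V$ in $\rep G_q$. Every finite-dimensional $M$ embeds in a module of this form. Indeed, a Weyl module of very dominant highest weight agrees with the Verma module down to any prescribed depth. So for $\lambda\gg0$ the dual of $M\ot k_{-\lambda}$ is a quotient of a sum of Weyl modules.

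If $M'$ is the cokernel of such an embedding, then $H^j\Xi(M)\cong H^{j-1}\Xi(M')$. Induction on $j$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:rankone}
Let $\langle\omega,\alpha_i^\vee\rangle=1$ and $M\in D^+(\mathscr H)$. The cone of $\epsilon_i$ on $M\ot k_\omega$ is isomorphic to $\D_i(M)\ot k_{\omega-\alpha_i}[1]$.
\end{lemma}

\begin{proof}
We first claim that $\D_i(N)=\D_i(N\ot k_{-\omega})=0$ implies $N=0$. The vanishing of $\D_i(N\ot k_\lambda)$ depends only on $m=\langle\lambda,\alpha_i^\vee\rangle$. If it holds for $m$, then by \eqref{eq:V} it holds for $m+1$ exactly when it holds for $m-1$. So it holds for all $\lambda$, and $\Ext^*_{B_q}(k,N\ot k_\lambda)=0$ for all $\lambda$. As $N$ is bounded below, $N=0$.

Let $C$ be the cone in question. Then $\D_iC=0$. Since $\D_i(k_{-\omega})=0$, the tensor identity gives $\D_i(C\ot k_{-\omega})\cong\D_iM$. Apply these two formulas with $C$ in place of $M$. By the claim, $\epsilon_i$ is then invertible on $C\ot k_\omega$. Using \eqref{eq:V} and $\D_i(C\ot V)=0$, we obtain
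\[
C\ot k_\omega\cong\D_i(C\ot k_\omega)\cong\D_i(C\ot k_{\omega-\alpha_i})[1]\cong\D_i(C\ot k_{-\omega})\ot k_{2\omega-\alpha_i}[1].
\]
The last term is $\D_i(M)\ot k_{2\omega-\alpha_i}[1]$.
\end{proof}

Let $\T\subset D^+(\mathscr H)$ be the thick subcategory generated by the objects $\O\ot Y'\ot Y$, with $Y'$ and $Y$ finite-dimensional left and right $\O_B$-comodules. It is stable under each $-\ot Y$. By the tensor identity it is stable under each $\D_i$.

\begin{proposition}\label{prop:diagonal}
The object $\O_B$ lies in $\T$.
\end{proposition}

\begin{proof}
Let $\mathscr D$ consist of those $M$ with $\D_G(M\ot Y)\in\T$ for all $Y$ in $D^b(\rep B_q)$. This class is stable under each $-\ot Y$. It is stable under $\D_i$, because transitivity of induction and the tensor identities give $\D_G(\D_iM\ot Y)\cong\D_G(M\ot\D_iY)$.

For a finite-dimensional module $Y$, the right comodule $\O_B\ot Y$ is injective, and its induction to $G_q$ is a Hopf module over $\O$. By the fundamental theorem of Hopf modules, $\D_G(\O_B\ot Y)\cong\O\ot Y'$, where $Y'$ is the finite-dimensional space of right coinvariants in $\O_B\ot Y$. So $\O_B\in\mathscr D$, and it suffices to prove $\mathscr D\subset\T$.

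Suppose $M\in\mathscr D$ is not in $\T$. Choose a reduced word $\w$, possibly empty, of maximal length such that $N=\D_\w M$ is not in $\T$. Let $w$ be its product, and put
\[
\omega=\sum_{i:\ s_iw>w}\omega_i,\qquad N'=N\ot k_\omega .
\]
We claim that the cone of $\epsilon_i$ on $N'$ lies in $\T$ for every $i$. If $s_iw<w$, then $\epsilon_i$ is invertible on $N$ by Lemma \ref{lem:descent}. In this case $k_\omega$ is a $P_{i,q}$-module, so $\epsilon_i$ is invertible on $N'$. If $s_iw>w$, then $\D_iN\in\T$ by maximality of $\w$, and Lemma \ref{lem:rankone} applies.

Let $\w_0$ be a reduced word for $w_0$. Since $\T$ is stable under all $\D_i$, the claim shows that the composite of counits $\D_{\w_0}N'\to N'$ has cone in $\T$. By Lemma \ref{lem:descent} we have $\D_{\w_0}N'\cong\D_G\D_{\w_0}N'$, and this is in $\T$ because $\D_{\w_0}N'\in\mathscr D$. So $N'$, and hence $N$, lies in $\T$. This is a contradiction.
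\end{proof}

\subsection{Yetter--Drinfeld modules for the Borel}
Define $YD(\O_B)$ by \eqref{eq:yd}, with free objects $L_B(Y)=\O_B\ot Y$.

\begin{lemma}\label{lem:borel}
The unit lies in the thick subcategory of $D^b(YD(\O_B))$ generated by the $L_B(k_\lambda)$.
\end{lemma}

\begin{proof}
Write $A=\O_B$. Under the adjoint coaction, $A$ is graded by non-negative sums of simple roots, with $A_0=k[X]$. Yetter--Drinfeld modules are graded $A$-modules by their weights. Any finitely generated one is a quotient of $L_B(Y)$ for a finite-dimensional $Y$, and $L_B(Y)$ is filtered by the $L_B(k_\lambda)$. By (II) it therefore suffices to treat an object $M$ which is finitely generated and projective over $A$.

As a graded module, $M\cong A\ot_{A_0}\bar M$, where $\bar M=A_0\ot_AM$ is projective over $A_0$ and has finitely many weights. Let $\lambda$ be a minimal weight of $M$. Since $B$ is negative, $M_\lambda=\bar M_\lambda$ is a subcomodule which is a sum of copies of $k_\lambda$. So $M'=AM_\lambda\cong A\ot_{A_0}M_\lambda$ is a Yetter--Drinfeld submodule. The quotient $M/M'$ is projective over $A$, and has fewer weights of generators.

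Choose a surjection $L_B(k_\lambda)^{\oplus n}\to M'$ and an $A_0$-linear section in weight $\lambda$. The $A$-linear extension of this section is colinear on generators, hence colinear by \eqref{eq:yd}. So $M'$ is a summand of $L_B(k_\lambda)^{\oplus n}$. Now induct on the number of weights of $\bar M$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:resolution}}
Let $\Y_B$ be the category of left $\O$-modules with a right $\O_B$-coaction satisfying \eqref{eq:yd}. Its free objects are $L'(Y)=\O\ot Y$. There is an exact functor $\mathscr H\to\Y_B$ which replaces the two coactions by
\[
m\mapsto m_0\ot m_1S^{-1}(m_{-1}).
\]
It sends the generators of $\T$ to objects $L'(Y)$ with $Y$ finite-dimensional, and sends $\O_B\ot k_\lambda$ to $L_B(k_\lambda)$. By Proposition \ref{prop:diagonal} and Lemma \ref{lem:borel}, $k$ lies in the thick subcategory of $D^b(\Y_B)$ generated by such $L'(Y)$.

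Induction $\ind M=M\,\square_{\O_B}\O$ lifts to a functor $\Y_B\to YD(\O)$, with action
\[
h(m\ot f)=h_2m\ot h_3fS^{-1}(h_1).
\]
The same formula makes $M\ot\O_B$ an object of $\Y_B$. It is injective as a comodule, and the coaction embeds $M$ into it. So $\Rind$ lifts as well, and $\Rind k=k$ by (I).

The natural map $L(\Rind Y)\to\Rind L'(Y)$ is invertible. Indeed, $\O$ is a union of finite-dimensional subbicomodules, each filtered by external products of simples. On the corresponding subquotients, the map is the tensor identity applied on both sides of $Y$. Finally, $\Rind Y$ lies in $D^b(\rep G_q)$, since $\D_G\cong\D_G\D_{\w_0}\cong\D_{\w_0}$. Applying $\Rind$ proves the theorem.\qed

\section{The diagonal for the small quantum group}\label{sect:small}

We now transfer Theorem \ref{thm:resolution} to the small quantum group.

\subsection{Recollections from \cite{Ne}}
Let $G$ be semisimple, with character lattice $X$ and root lattice $Q$. The parameter $q$ is regarded as a symmetric bicharacter on $X$. For almost-simple $G$ it is $q(\lambda,\mu)=\eta^{n(\lambda,\mu)}$. Here short roots have square length $2$, the integer $n$ clears denominators, and $\eta$ is an $n$-th root of the scalar parameter $\zeta$. Put
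\[
X^{\text{M\"ug}}=\{\lambda:q(\lambda,-)^2=1\},\qquad X^{\rm Tan}=\{\lambda\in X^{\text{M\"ug}}:q(\lambda,\lambda)=1\}.
\]
For a finite index sublattice $X_1$ in the radical of $q$, let $\U(X,X_1)$ be the braided category of $X/X_1$-graded modules over Lusztig's small quantum algebra. The following facts are established in \cite{Ne}, extending \cite{AG}.
\begin{enumerate}
\item[(N1)] The maximal Tannakian subcategory $\mathscr E$ of the M\"uger center of $\rep G_q$ is $\rep\check G$, for a semisimple group $\check G$. It is the whole M\"uger center if $X^{\rm Tan}=X^{\text{M\"ug}}$.
\item[(N2)] The de-equivariantization $\C$ of $\rep G_q$ along $\mathscr E$ is a finite braided tensor category. It is the representation category of a quasi-Hopf algebra $u(G_q)$.
\item[(N3)] For a suitable $X_1$, $\C$ is also the de-equivariantization of $\U(X,X_1)$ by a finite abelian group.
\end{enumerate}

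Write $\check\O=\O(\check G)$. Ind-objects of $\C$ are $\check\O$-modules in $\Rep G_q$, and we let $\pi:\rep G_q\to\C$ be the free module functor. The following properties are formal. For $E$ in $\mathscr E$ we have $\pi E=E\ot_k\1$. Every object of $\C$ is a quotient of some $\pi V$. The space $E=\Hom_\C(\pi V,\pi W)$ is a $\check G$-module, and the evaluation map is the image under $\pi$ of a morphism
\begin{equation}\label{eq:ev}
E\ot V\to W .
\end{equation}
If $X^{\rm Tan}=X^{\text{M\"ug}}$ then $\C$ is non-degenerate. Indeed, a transparent object of $\C$ is then an $\check\O$-module in $\Rep\check G$, and so is a sum of copies of $\1$.

\begin{theorem}\label{thm:small}
If $G$ is almost-simple and simply-connected, then $\C=\rep u(G_q)$ satisfies $(\Delta)$.
\end{theorem}

\subsection{The relative center}
Let $\Y$ be the monoidal category of objects $M$ in $\Ind\C$ equipped with a half-braiding $\gamma_V:\pi V\ot M\to M\ot\pi V$, natural in $V\in\rep G_q$.

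For $E$ in $\mathscr E$, the maps $\gamma_E$ are operators on $E\ot_kM$, and together they define an action of $\check\O$ on $M$. This action commutes with all $\gamma_V$, by naturality with respect to the braiding $E\ot V\to V\ot E$. So $\Y$ is $\check\O$-linear, and $\check\O$ acts on tensor products through its coproduct.

Suppose the augmentation ideal $\mathfrak m\subset\check\O$ kills $M$. Then \eqref{eq:ev} shows that $\gamma$ is natural for all maps $\pi V\to\pi W$ in $\C$, so $\gamma$ extends uniquely to $\C$. Thus $\Ind Z(\C)$ is the full subcategory of $\Y$ killed by $\mathfrak m$. The braiding of $\C$ gives a section $\iota:\Ind\C\to\Ind Z(\C)\subset\Y$ of the forgetful functor.

The forgetful functor $\Y\to\Ind\C$ has left adjoint $\tilde L(N)=\int^V\pi V^*\ot N\ot\pi V$. We have $\tilde L(N)/\mathfrak m\tilde L(N)=L(N)$ by uniqueness of adjoints. Since $\pi$ preserves colimits, the exact functor $\pi:YD(\O)\to\Y$ sends $L(V)$ to $\tilde L(\pi V)$.

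Let $\omega:\C\to\mathrm{Vect}$ be the quasi-tensor functor provided by (N2). It sends $\Y$ to $\check\O$-modules, compatibly with tensor products. We call $M$ flat if $\omega M$ is flat. The next proof is a standard translation argument; cf.\ \cite{AG}.

\begin{lemma}\label{lem:flat}
Each $\tilde L(N)$ is flat over $\check\O$.
\end{lemma}

\begin{proof}
By the projection formula $\tilde L(N)\cong\tilde L(\1)\ot\iota N$, so it suffices to treat $M=\tilde L(\1)$.

Choose $V_0$ so that $\pi V_0$ surjects onto a projective generator. By \eqref{eq:ev}, every $V$ is a quotient of some $E\ot V_0$. The image of the $(E\ot V_0)$-component of the coend is obtained from the $V_0$-component by acting with matrix coefficients of $E$. So $M$ is finitely generated over $\check\O$. It is faithful, since it contains the coend $\check\O\ot_k\1$ over $\mathscr E$. Thus the fiber $M_g$ at each closed point $g\in\check G$ is nonzero and of finite length.

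The projection formula gives $M\ot M_g\cong\tilde L(M_g)\cong M\ot\iota M_g$ in $\Y$. Put $d=\dim\omega M_g$. As an $\check\O$-module, the left side is the translate by $g$ of $(\omega M)^{\oplus d}$, and the right side is $(\omega M)^{\oplus d}$. Taking fibers at $g$ gives $\dim\omega M_1=\dim\omega M_g$. As $\check G$ is reduced, $\omega M$ is locally free.
\end{proof}

\subsection{The proof of Theorem \ref{thm:small}}
Every $M$ in $\Y$ is a quotient of the flat object $\tilde L(M)$. So the inclusion $D^-(\Ind Z(\C))\to D^-(\Y)$ has a left adjoint $k\ot^{\rm L}_{\check\O}-$, and this adjoint sends $\tilde L(N)$ to $L(N)$. By Theorem \ref{thm:resolution},
\[
\Lambda:=k\ot^{\rm L}_{\check\O}\1\ \in\ \langle R(\1)\rangle\subset D(Z(\C)).
\]
It remains to identify $\Lambda$ with a Koszul object.

Resolving $k$ over $\check\O$ shows that, in $D^-(\Y)$, $\Lambda$ is the sum of the objects $\Tor^{\check\O}_j(k,k)\ot_k\1[j]$. Since $\check G$ is smooth, $\Ext^*_{\check\O}(k,k)$ is the exterior algebra on a basis $\theta_1,\dots,\theta_n$ of $\Ext^1_{\check\O}(k,k)$. In $D(Z(\C))$, the truncation $\tau_{\geq-1}\Lambda$ is the fiber of a map $\1\to\Tor_1^{\check\O}(k,k)\ot_k\1[2]$. Pairing with the $\theta_i$ gives classes $z_i\in\Ext^2_{Z(\C)}(\1,\1)$. They vanish in $D^-(\Y)$, so $F(z_i)=0$.

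Let $K_i$ be the fiber of $z_i$, which is a shift of $K(z_i)$. By construction there is a map $\Lambda\to K_i$ which is the identity on $H^0$ and is $\theta_i$ on $H^{-1}$. Let $f_i:\1\to K_i$ be its adjoint in $D^-(\Y)$. In the derived category of $\check\O$-modules, $\omega f_i$ is
\[
(1,\theta_i):k\to k\oplus k[1].
\]
So the components of $\omega(f_1\ot\dots\ot f_n)$ are, up to sign, the products $\theta_{i_1}\cdots\theta_{i_j}$ with $i_1<\dots<i_j$. These form a basis of $\Ext^*_{\check\O}(k,k)$, the dual of $\Tor_*^{\check\O}(k,k)$. Hence the adjoint map $\Lambda\to K_1\ot\dots\ot K_n$ is an isomorphism on cohomology, and $K(z)\in\langle R(\1)\rangle$.\qed

\section{Changing the grouplikes}\label{sect:isog}

Call two braided finite tensor categories \emph{isogenous} if they are connected by a chain of the following moves and their inverses:
\begin{itemize}
\item passing to the trivial component of a grading by a finite group;
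\item equivariantizing by a finite group of braided autoequivalences.
\end{itemize}

\begin{proposition}\label{prop:isog}
The Hopkins property is invariant under isogeny.
\end{proposition}

The only real work is in de-equivariantization, where cohomology grows. For this we use a variant of Carlson's connectedness theorem \cite{Ca}.

\subsection{Connectedness}
Let $\Z$ be braided and satisfy (Fg). For a homogeneous ideal $\mathfrak a\subset\mathrm H(\Z)$, write $K(\mathfrak a)$ for the Koszul object on a set of generators. For a homogeneous prime $\p$, let $D_\p$ be the idempotent completion of the quotient of $D(\Z)$ by the $K(f)$ with $f\notin\p$. Graded morphisms between objects of $D(\Z)$ are simply localized at $\p$ in $D_\p$ \cite[\S 3]{Ba10}. In particular $\End_{D_\p}(\1)$ is a local ring.

\begin{lemma}\label{lem:conn}
Suppose that $\langle K(\p)\rangle=\langle N_1\oplus N_2\rangle$ and $N_1\ot N_2=0$ in $D_\p$. Then $N_1=0$ or $N_2=0$ in $D_\p$.
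\end{lemma}

\begin{proof}
By rigidity there are no nonzero maps between $\langle N_1\rangle$ and $\langle N_2\rangle$, so $\langle K(\p)\rangle$ is their direct sum. Let $e$ be the natural idempotent projecting onto $\langle N_1\rangle$. It commutes with tensoring by any object.

Let $y_1,\dots,y_r$ be powers of generators of $\p$ which kill $N_1\oplus N_2$, and let $u:\1\to K(y)$ be the canonical map. Then each $N_j\ot u$ is a split monomorphism. We claim that $eu=uh$ for some $h\in\End_{D_\p}(\1)$.

Take any object $X$. The $y_i$-power torsion in $\Hom^*(\1,X)$ is killed by some $y_i^{m-1}$. The comparison map $K(y_i^m)\to K(y_i)$ multiplies boundary maps by $y_i^{m-1}$. So it carries every map $\1\to X\ot K(y_i^m)$ to one which factors through $X$. Choose exponents $m_1,\dots,m_r$ successively in this way, with $X=K(y_1^{m_1},\dots,y_{i-1}^{m_{i-1}})$ at the $i$-th step.

We obtain $u':\1\to K'=K(y_1^{m_1},\dots,y_r^{m_r})$ and $\phi:K'\to K(y)$ with $\phi u'=u$, such that $\phi v$ factors through $u$ for every $v:\1\to K'$. As $eu=\phi eu'$, the claim follows.

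Tensoring $eu=uh$ with $N_1$ and $N_2$ shows that $h$ acts as $1$ on $N_1$ and as $0$ on $N_2$. One of $h$ and $1-h$ is a unit, so one of the $N_j$ vanishes.
\end{proof}

\subsection{The proof of Proposition \ref{prop:isog}}
\emph{Gradings.} Let $\Z_e$ be the trivial component of $\Z$. The two categories have the same cohomology, and (Fg) holds for both or neither. An object $M=\bigoplus M_g$ generates the same ideal as the object $\bigoplus M_g\ot M_g^*$ of $D(\Z_e)$. Projecting to the trivial component shows that an ideal of $D(\Z_e)$ is recovered from the ideal it generates in $D(\Z)$. So the Hopkins property holds for both or neither.

\emph{Equivariantization.} Let $\Gamma$ act on $\Z$. Let $U:\Z^\Gamma\to\Z$ be the forgetful functor and $I$ its right adjoint. Then $UI(M)=\bigoplus_g gM$, the unit is a summand of $I(\1)$, and $\mathrm H(\Z^\Gamma)=\mathrm H(\Z)^\Gamma$. By adjunction and Noether's finiteness theorem, (Fg) holds for both categories or neither.

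Suppose $\Z$ has the Hopkins property, and take $M$ in $D(\Z^\Gamma)$. The support of $UM$ is $\Gamma$-stable, so $\langle UM\rangle=\langle UK(y)\rangle$ for invariant classes $y$. Apply $I$ and the projection formula to get $\langle M\rangle=\langle K(y)\rangle$.

Suppose conversely that $\Z^\Gamma$ has the Hopkins property. Then for every $N$ in $D(\Z)$, the sum $\bigoplus_g gN$ generates the same ideal as a Koszul object. Take $M$ in $D(\Z)$, with annihilator $\mathfrak a$. We must show $K(\mathfrak a)\in\langle M\rangle$. If not, choose a homogeneous ideal $\p\supset\mathfrak a$ maximal with $K(\p)\notin\langle M\rangle$. It is prime, since $K(ff')$ is built from $K(f)$ and $K(f')$.

The object $N=M\ot K(\p)$ has support $V(\p)$. Let $\Gamma_\p$ be the stabilizer of $\p$. Choose a maximal subset $\Omega\subset\Gamma_\p$, containing $1$, such that $N_1=\bigotimes_{g\in\Omega}gN$ is nonzero in $D_\p$. In $D_\p$ there are three cases:
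\begin{itemize}
\item if $g\notin\Gamma_\p$, then $gN_1=0$;
\item if $g\in\Gamma_\p$ and $g\Omega=\Omega$, then $gN_1\cong N_1$;
\item if $g\in\Gamma_\p$ and $g\Omega\neq\Omega$, then $N_1\ot gN_1=0$.
\end{itemize}
Let $N_2$ be the sum of the $gN_1$ of the third kind. The sum of all $gN_1$ generates a Koszul ideal whose support contains $\p$. Hence $\langle N_1\oplus N_2\rangle=\langle K(\p)\rangle$ in $D_\p$. By Lemma \ref{lem:conn}, $N_2=0$ there, and so $K(\p)\in\langle M\rangle$ in $D_\p$.

It follows that $K(\p)\in\langle M\oplus K(f)\rangle$ in $D(\Z)$ for some $f\notin\p$. By maximality of $\p$ we have $K(\p)\ot K(f)\in\langle M\rangle$, and therefore $K(\p)\ot K(\p)\in\langle M\rangle$. By Lemma \ref{lem:koszul}, $K(\p)\in\langle M\rangle$, a contradiction.\qed

\section{Thick ideals and spectra for (Q) and (P)}\label{sect:main}

\begin{theorem}\label{thm:main}
Every category in {\rm(Q)} or {\rm(P)} has the Hopkins property, and so satisfies all conclusions of Proposition \ref{prop:hopkins}.
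\end{theorem}

\subsection{(Q) Small quantum groups}
If $X_2\subset X_1$, then $\U(X,X_1)$ is the de-equivariantization of $\U(X,X_2)$ along the one-dimensional modules with weights in $X_1/X_2$. If $X_1\subset Q$, then $\U(X,X_1)$ is graded by $X/Q$, with trivial component $\U(Q,X_1)$. By (N3), $\rep u(G_q)$ is therefore isogenous to $\U(Q,NQ)$ for sufficiently divisible $N$.

The category $\U(Q,NQ)$ is a Deligne product over the irreducible factors of the root system. For each factor, its isogeny class depends only on $\zeta^2$. Indeed, replacing $\zeta$ by $-\zeta$ multiplies $q|_Q$ by the alternating bicharacter $(-1)^{(\lambda,\mu)}$. For the adjoint group, this changes $\rep G_q$ only by a cocycle twist.

Non-degeneracy and $(\Delta)$ are stable under Deligne products. By Theorem \ref{thm:diag}, Theorem \ref{thm:small}, and Proposition \ref{prop:isog}, the case (Q) now follows from the next lemma.

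\begin{lemma}
Let $G$ be almost-simple and simply-connected, and fix $\zeta^2$. One can choose $\zeta$ and $\eta$ so that $X^{\rm Tan}=X^{\text{\rm M\"ug}}$.
\end{lemma}

\begin{proof}
Let $l$ be the order of $\zeta^2$. If $l$ is odd, choose $\zeta$ and $\eta$ of odd order. Then $q(\lambda,\lambda)^2=1$ implies $q(\lambda,\lambda)=1$.

If $l$ is even, then $\zeta$ has order $2l$, and we choose $\eta$ of order $2nl$. For $\lambda\in X^{\text{M\"ug}}$ we get $(\lambda,X)\subset l\mathbb Z$. So $m=(\lambda,\lambda)/l$ is an integer, and $\nu=\lambda/l$ lies in the coroot lattice. If $r\leq3$ is the lacing number, then $r(\nu,\nu)$ is even. Hence $rm=lr(\nu,\nu)$ is divisible by $4$, and $m$ is even. Thus $q(\lambda,\lambda)=\eta^{nlm}=1$.
\end{proof}

\subsection{(P) Pointed Hopf algebras}
Let $\mathsf u$ be as in (P), with grouplikes $\Gamma$ and infinitesimal braiding $V$. By \cite{An,AGI}, $\mathsf u$ is a cocycle deformation of $\mathcal B(V)\rtimes k\Gamma$, where $\mathcal B=\mathcal B(V)$ is the Nichols algebra. Drinfeld centers are unchanged by cocycle deformation and Morita equivalence. So by Corollary \ref{cor:center} it suffices to prove the Hopkins property for $\Z=Z(\rep(\mathcal B\rtimes k\Gamma))$.

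The category $\Z$ consists of Yetter--Drinfeld modules over $\mathcal B$ in the braided category of $(\Gamma\times\hat\Gamma)$-graded spaces \cite{Be}. Let $V$ have a basis of degrees $(g_i,\chi_i)$, and put $q_{ij}=\chi_j(g_i)$. Cartan type means that
\[
q_{ii}\neq1,\qquad q_{ij}q_{ji}=q_{ii}^{a_{ij}},\qquad 0\leq-a_{ij}<\operatorname{ord}(q_{ii})\quad(i\neq j).
\]
The Cartan matrix $(a_{ij})$ is of finite type \cite{He}. On each component of the Dynkin diagram choose $\zeta$ with $q_{ii}=\zeta^{(\alpha_i,\alpha_i)}$. The bicharacters $(q_{ij})$ and $q=\zeta^{(-,-)}$ on $Q$ then define the same quadratic form.

Let $Q_0$ be the kernel of the map $Q\to\Gamma\times\hat\Gamma$ sending $\alpha_i$ to $(g_i,\chi_i)$. The category $\Z$ is graded by the cokernel. Its trivial component consists of Yetter--Drinfeld modules in $Q/Q_0$-graded spaces. For sufficiently divisible $N$, this is a de-equivariantization of the corresponding category for $Q/NQ$.

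The two bicharacters on $Q/NQ$ differ by an alternating one. So they define equivalent braided categories, and the equivalence matches the Nichols algebras. For the bicharacter $q$, the inequalities above ensure that the Nichols algebra is the positive part of the small quantum algebra \cite{Lu,Le}. Its Yetter--Drinfeld modules form $\U(Q,NQ)$, by the presentation of that algebra as a quantum double (see e.g.\ \cite{GLO}). Thus $\Z$ is isogenous to a category in (Q). This completes the proof of Theorem \ref{thm:main}.\qed

\subsection{The tensor product property}
Let $u_q(B)$ be the quantum Borel of \cite[\S 3.5]{NP1}, now in arbitrary type. It belongs to (P). This includes the small orders at which Lusztig's algebra is not generated by simple root vectors, since it is then a Nichols algebra of another Cartan type \cite{Le}.

\begin{corollary}\label{cor:main}
For $\C=\rep u(G_q)$ or $\C=\rep u_q(B)$, we have $\cSpec(\stab(\C))\cong\Proj\Ext^*_\C(\1,\1)$, and $\supp(M\ot N)=\supp(M)\cap\supp(N)$ for all $M$ and $N$.

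Let $G$ be almost-simple, and let $q$ have odd order larger than the Coxeter number and prime to $3$ in type $G_2$. Then the two spectra are $\mathbb P(\mathcal N)$ and $\mathbb P(\mathfrak n)$, and every finite-dimensional $u(G_q)$-module $M$ satisfies
\[
\supp(M|_{u_q(B)})=\supp(M)\cap\mathbb P(\mathfrak n).
\]
\end{corollary}

\begin{proof}
In both categories all objects centralize the simples, naturally in the object. For the Borel this is \cite[Lemma 3.7]{NP1}. So all classes are central, and Proposition \ref{prop:hopkins} applies. At large order, \cite{GK} identifies the cohomology rings with functions on the nilpotent cone $\mathcal N$ and on $\mathfrak n$, compatibly with restriction.
\end{proof}

The last formula appears in \cite{BKN,Co} for modules which extend to the big quantum group.

\section{Closing remarks on general finite tensor categories}\label{sect:closing}

The natural general statement is that every finite tensor category has the Hopkins property. This would contain both the finite generation conjecture of Etingof and Ostrik and the conjecture of \cite{NVY2}. We have not proved it. Corollary \ref{cor:center} reduces it to Drinfeld centers, and so to non-degenerate braided categories.

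Among pointed Hopf algebras over abelian groups, the remaining cases are those not of Cartan type. Our method does not reach them. The proof of Proposition \ref{prop:diagonal} needs each minimal parabolic to behave like a $\mathbb P^1$-bundle, and Lemma \ref{lem:borel} needs finite global dimension. Neither is available at a non-Cartan root.

\begin{question}
Let $\mathsf u$ be the bosonization of a finite-dimensional Nichols algebra of diagonal type. Does $Z(\rep\mathsf u)$ have the Hopkins property?
\end{question}

\end{document}
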